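\documentclass[10pt,leqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Upwind filtering of exclusion processes]
{Upwind filtering of exclusion processes:\\
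convergence to equilibrium in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the exclusion process on $\Z^d$ with a translation
invariant jump law whose support generates $\Z^d$. We prove that from
every ergodic initial distribution of density $\rho$ the process
converges to the Bernoulli measure of density $\rho$. There is no
assumption on the dimension, or on the symmetry, range or moments of
the jumps. The proof measures the interaction between regions of high
and low density through a one-sided (upwind) filter, namely the
resolvent of the underlying random walk. It also identifies the
relaxation time with the filter size needed to flatten the initial
data. As a consequence, for jumps of finite range, the
multi-dimensional hydrodynamic limit extends from product initial
measures to all initial data, deterministic or random, whose filtered
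density converges strongly.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

The exclusion process, introduced by Spitzer \cite{Spitzer}, is a basic
microscopic model of nonlinear transport. Each site of $\Z^d$ holds at
most one particle. A particle at $x$ attempts to jump to $x+z$ at rate
$p(z)$, and it succeeds if that site is vacant. For jumps of finite
range, the density on large scales is governed by the conservation law
\begin{equation}\label{eq:CL}
  \partial_t u+v\cdot\nabla f(u)=0,\qquad
  f(u)=u(1-u),\qquad v=\sum_z zp(z),
\end{equation}
see \cite{Rezakhlanou}. We refer to \cite{KL,Liggett85} for the general
theory.

The Bernoulli product measures $\nu_\rho$, $\rho\in[0,1]$, are
stationary. Liggett \cite{Liggett76} showed that, for irreducible
jumps, their mixtures are the only translation invariant stationary
measures. The corresponding convergence problem asks whether
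\begin{equation}\label{eq:problem}
  \mu S(t)\longrightarrow\nu_\rho\qquad\text{as $t\to\infty$},
\end{equation}
whenever $\mu$ is translation invariant and ergodic with density
$\rho$. Here $\mu S(t)$ is the law at time $t$. The difficulty is that
ergodicity holds at each finite time but may be lost in the limit. The
particles could separate into ever larger regions of different
densities, and the limit would then be a nontrivial mixture.

For symmetric $p$, \eqref{eq:problem} follows from duality
\cite[Chapter VIII]{Liggett85}. Andjel \cite{Andjel} studied the
asymmetric problem on $\Z^d$ in 1981 and proved \eqref{eq:problem} for
nearest-neighbour jumps on $\Z$. Jumps of finite range on $\Z$ were
treated by Mountford \cite{Mountford} when $v=0$, and by Bahadoran and
Mountford \cite{BM} when $v\ne0$. The one-dimensional theory can use
the stability of partial sums of particle numbers \cite{BrM,MRS}, which
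has no counterpart for $d\ge2$. Convergence results for some
inhomogeneous product measures in higher dimensions are given in
\cite{BL}. As far as we know, \eqref{eq:problem} has remained open for
processes with a drift in every dimension $d\ge2$, and for general
jumps of infinite range even when $d=1$.

There is a macroscopic obstruction in higher dimensions. Any pattern of
stripes parallel to $v$ is a steady entropy solution of \eqref{eq:CL},
so the conservation law alone cannot rule out phase separation. One has
to use the nonlinearity along $v$, on the scale $t$, together with the
diffusion across $v$, on the scale $\sqrt t$. For a general $p$, neither
$v$ nor these scales need exist.

We handle all cases at once by borrowing the idea of upwind filtering
from Coclite, Karlsen and Risebro \cite{CKR}. They split a flux into
monotone parts according to the wave speed, and average each part with
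a non-increasing kernel supported on the upwind side. The derivative of
such a kernel has one sign away from the origin, and this produces an
entropy inequality. Their exponential filter is the resolvent
$(I-\alpha\partial_x)^{-1}$ \cite[Section 6]{CKR}. We replace
$\partial_x$ by the generator of the random walk, and define
\begin{equation}\label{eq:filter}
  U_\alpha=(I-\alpha\cL)^{-1},\qquad
  \cL X(x)=\sum_zp(z)\bigl(X(x+z)-X(x)\bigr).
\end{equation}
The kernel of $U_\alpha$ is the law of the walk at an exponential time
of mean $\alpha$, so it has the right extent in every direction.

Let $\eta_t$ have a translation invariant initial law, couple it to a
process $\xi_t$ with law $\nu_\rho$, and let $\Delta(t)$ be the density
of sites at which they differ. Our main estimate states that for every
$\eps>0$ and all large $\alpha$,
\begin{equation}\label{eq:intro-main}
  \Delta(\alpha)\le\eps+C_\eps\,\E\abs{U_\alpha\eta_0(0)-\rho}^2,
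\end{equation}
uniformly in the initial law. It holds for every $p$ whose support
generates $\Z^d$, and together with the mean ergodic theorem it proves
\eqref{eq:problem}. It also removes the assumption of product initial
measures from the hydrodynamic limit of Rezakhlanou
\cite{Rezakhlanou}. For $d=1$ that extension is known
\cite{BGRS,BM}. We do not address convergence at a fixed site from a
single non-periodic configuration, which \cite{BM} obtains in one
dimension.

To explain the proof, we split $\eta_t-\xi_t$ into its positive and
negative parts, with local densities $a$ and $b$. On a suitable time
interval, both parts are almost conserved and $ab\approx0$. Their fluxes
are then $f'(\rho)a-a^2$ and $f'(\rho)b+b^2$, so $b$ travels faster than
$a$. Filtering $a$ on the side towards which $b$ moves, we obtain
\begin{equation}\label{eq:intro-riccati}
  \alpha\frac{d}{dt}\E\bigl[b\,U_\alpha a\bigr]\approx
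  \E\bigl[b^2\,U_\alpha a+b\,U_\alpha (a^2)\bigr]
  \ge\bigl(\E\bigl[b\,U_\alpha a\bigr]\bigr)^2 .
\end{equation}
A bounded quantity cannot obey this inequality for long unless it is
small to begin with.

Several ingredients come from earlier work. The quantity in
\eqref{eq:intro-riccati} is an interaction potential in the spirit of
Glimm \cite{Glimm}. Its evolution is a div-curl identity, as in
\cite{GP,Tartar}; see \cite{FT} for compensated compactness in particle
systems. We use Liggett's coupling \cite{Liggett76}, and the entropy
and Feynman--Kac estimates of \cite{GPV,KL}. Finally, we represent the
two parts of $\eta_t-\xi_t$ through a third process started from the
maximum of the first two, much as Crandall and Majda \cite{CM} derive
entropy inequalities for monotone schemes. Because of this, the sharp
estimates are needed only for single exclusion processes, whose
stationary measures are explicit.

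Section \ref{sec:filter} collects the properties of the filter. The
main theorem is stated and proved in Section \ref{sec:main}, and it is
applied to the hydrodynamic limit in Section \ref{sec:hydro}. Section
\ref{sec:examples} gives examples.

\section{The upwind filter of a random walk}\label{sec:filter}

Throughout, $d\ge1$ and $p$ is a probability measure on
$\Z^d\setminus\{0\}$ such that
\begin{equation}\label{eq:irr}
  \text{the support of $p$ generates the group $\Z^d$.}
\end{equation}
The letter $C$ denotes constants depending only on $p$.

A \emph{field} is a bounded real random function $X$ on $\Z^d$. Fields
that occur together have a translation invariant joint law. We write
\[
  \ip XY=\E[X(0)Y(0)],\qquad \norm X^2=\ip XX,\qquad \E X=\E[X(0)],
\]
and $\nabla_zX(x)=X(x+z)-X(x)$. A summable kernel $\kappa$ acts by
$\kappa X(x)=\sum_z\kappa(z)X(x+z)$, and its symbol is
$\hat\kappa(\theta)=\sum_z\kappa(z)e^{iz\cdot\theta}$, where
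$\theta\in(\R/2\pi\Z)^d$. These operators commute, and the adjoint
$\kappa^*$ has kernel $\kappa(-z)$. If $m_X$ is the spectral measure of
$X$, then
\begin{equation}\label{eq:spectral}
  \norm{\kappa X}^2=\int\abs{\hat\kappa}^2dm_X,\qquad
  \ip X{\kappa X}=\int\operatorname{Re}\hat\kappa\,dm_X .
\end{equation}
Moreover $m_X(\{0\})\ge(\E X)^2$, with equality if $X$ is ergodic. We
normalize $d\theta$ to have total mass one.

Split the operator $\cL$ of \eqref{eq:filter} as
\[
  \cL=\cS+\cA,\qquad \cS=\tfrac12(\cL+\cL^*),\qquad
  \cA=\tfrac12(\cL-\cL^*).
\]
The symbols of $\cS$ and $\cA$ are $-\psi$ and $i\chi$, where
\[
  \psi(\theta)=\sum_zp(z)(1-\cos z\cdot\theta),\qquad
  \chi(\theta)=\sum_zp(z)\sin z\cdot\theta .
\]
By \eqref{eq:irr}, $\psi(\theta)>0$ for $\theta\ne0$. The skew-adjoint
operator $\cA$ takes the place of $v\cdot\nabla$. We use two families of
probability kernels, the \emph{upwind filter} and the \emph{symmetric
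filter},
\[
  U_\alpha=\int_0^\infty e^{-r}e^{\alpha r\cL}\,dr,\qquad
  P_\sigma=e^{\sigma\cS}.
\]
Their symbols are $(1+\alpha\psi-i\alpha\chi)^{-1}$ and
$e^{-\sigma\psi}$. By dominated convergence, the quantities
\[
  \omega(\alpha)=\int|\hat U_\alpha|^2d\theta,\qquad
  \gamma(\sigma)=\int e^{-2\sigma\psi}d\theta=\sum_xP_\sigma(x)^2
\]
tend to zero at infinity. If $\xi$ has law $\nu_\rho$, then
\begin{equation}\label{eq:bernoulli}
  \norm{U_\alpha\xi-\rho}^2\le\omega(\alpha),\qquad
  \norm{P_\sigma\xi-\rho}^2\le\gamma(\sigma).
\end{equation}

\begin{lemma}\label{lem:filter}
  Let $0<\alpha\le\alpha'$, $\sigma>0$, and let $X$ be a field. Then
  \begin{gather}
    \alpha\cA U_\alpha=U_\alpha-I-\alpha\cS U_\alpha,
    \label{eq:resolvent}\\
    \alpha|\chi\hat U_\alpha|\le1,\qquad
    \alpha\psi|\hat U_\alpha|\le1,\qquad
    \sigma\psi\hat P_\sigma\le1,\label{eq:symbols}\\
    \norm{U_{\alpha'}X}\le\norm{U_\alpha X}
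    \le\frac{\alpha'}{\alpha}\norm{U_{\alpha'}X},\label{eq:sizes}\\
    \ip X{U_\alpha X}\ge(\E X)^2.\label{eq:positive}
  \end{gather}
  If $X$ is ergodic, then $\norm{U_\alpha X-\E X}\to0$ as
  $\alpha\to\infty$.
\end{lemma}

\begin{proof}
  The identity \eqref{eq:resolvent} restates
  $(I-\alpha\cL)U_\alpha=I$, and \eqref{eq:symbols} is read off from the
  symbols. Since $\psi\ge0$, the function $|\hat U_\alpha|$ is
  non-increasing in $\alpha$, while $\alpha|\hat U_\alpha|$ is
  non-decreasing. This gives \eqref{eq:sizes}. We have
  $\operatorname{Re}\hat U_\alpha\ge0$ and $\hat U_\alpha(0)=1$, which
  gives \eqref{eq:positive}. Finally, $\hat U_\alpha\to0$ away from the
  origin, and for ergodic $X$ the spectral measure of $X-\E X$ has no
  atom at the origin.
\end{proof}

\section{Upwind filtered exclusion processes}\label{sec:main}

The exclusion process on $\{0,1\}^{\Z^d}$ has the generator
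\[
  \Omega g(\eta)=\sum_{x,z}p(z)\,\eta(x)\bigl(1-\eta(x+z)\bigr)
  \bigl(g(\eta^{x,x+z})-g(\eta)\bigr),
\]
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged.
In the \emph{basic coupling}, each ordered pair $(x,x+z)$ carries a
Poisson clock of rate $p(z)$. When it rings, the jump from $x$ to $x+z$
is made in every copy in which it is allowed. Finitely many coupled
copies form a Feller process, local functions are a core, and the
sitewise order between copies is preserved \cite[Chapters I and
VIII]{Liggett85}. For a translation invariant initial law, the density
$\E\eta_t$ is constant in time.

A \emph{discrepancy} between coupled copies $\eta,\xi$ is a site at
which $\eta-\xi=\pm1$. A ring removes two discrepancies if the two
sites involved carry discrepancies of opposite signs. Otherwise it
preserves their number on these sites. Hence, for a translation
invariant joint law, $\Delta(t)=\E\abs{\eta_t-\xi_t}$ satisfies
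\begin{equation}\label{eq:contraction}
  \Delta'(t)=-2\sum_zp(z)\,
  \Prob(\text{opposite discrepancies at $0$ and $z$ at time $t$})\le0 .
\end{equation}

\begin{theorem}\label{thm:main}
  Assume \eqref{eq:irr}. Let $(\eta_t,\xi_t)$ be coupled exclusion
  processes with a translation invariant joint initial law, where
  $\eta_0$ has law $\mu$ and $\xi_0$ has law $\nu_\rho$.
  \begin{itemize}
  \item[\textbf{a}] If $\mu$ is ergodic with density $\rho$, then
    \begin{equation}\label{eq:conv}
      \Delta(t)\to0\quad\text{and}\quad
      \mu S(t)\to\nu_\rho\ \text{weakly},\qquad\text{as $t\to\infty$}.
    \end{equation}
    For any translation invariant $\mu$, the law $\mu S(t)$ converges
    to $\int\nu_r\,\pi(dr)$, where $\pi$ is the law under $\mu$ of the
    limiting density in large cubes.

  \item[\textbf{b}] For every $\eps>0$ there are $C_\eps$ and
    $\alpha_\eps$, depending only on $p$ and $\eps$, such that
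    \begin{equation}\label{eq:upper}
      \Delta(\alpha)\le\eps+C_\eps\norm{U_\alpha\eta_0-\rho}^2
      \qquad\text{for all $\alpha\ge\alpha_\eps$}.
    \end{equation}

  \item[\textbf{c}] Conversely, for $0<t\le\alpha$,
    \begin{equation}\label{eq:lower}
      \norm{U_\alpha\eta_0-\rho}\le\sqrt{\Delta(t)}
      +C\sqrt{t/\alpha}+\sqrt{\omega(\alpha)} .
    \end{equation}
  \end{itemize}
\end{theorem}

\begin{remark}\label{rem:criterion}
  Consider a sequence of such pairs and sizes $\alpha_n\to\infty$.
  Parts \textbf{b} and \textbf{c}, with \eqref{eq:sizes}, show that
  \[
    \norm{U_{\alpha_n}\eta^n_0-\rho_n}\to0
    \quad\Longleftrightarrow\quad
    \Delta_n(\tau\alpha_n)\to0\ \text{ for every $\tau>0$}.
  \]
  In this sense the relaxation time is the filter size that flattens the
  initial data. Assumption \eqref{eq:irr} cannot be dropped from part
  \textbf{a}, since particles stay in their coset of the group generated
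  by the support of $p$.
\end{remark}

Two of our estimates are first proved on the torus
$\mathbb T_M=(\Z/M\Z)^d$, with jumps taken modulo $M$. Given a
translation invariant $\mu$, we start the process on $\mathbb T_M$ from
the restriction of $\mu$ to $\{1,\dots,M\}^d$, shifted uniformly at
random on the torus. Regard configurations on $\mathbb T_M$ as periodic
configurations on $\Z^d$. As $M\to\infty$, the initial laws converge
weakly to $\mu$, and the generators converge uniformly on each local
function. Hence the finite-dimensional distributions converge to those
of the process on $\Z^d$ \cite[Theorems 1.6.1 and 4.2.11]{EK}.

The uniform measure $\nu$ on $\{0,1\}^{\mathbb T_M}$ is stationary. For
a probability density $F$ with respect to $\nu$, set
\[
  \hd(x,y)^2=\int\Bigl(\sqrt{F(\eta^{x,y})}-\sqrt{F(\eta)}\Bigr)^2d\nu,
  \qquad
  \cD(F)=\frac14\sum_{x\in\mathbb T_M}\sum_zp(z)\,\hd(x,x+z)^2 .
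\]
Then $\cD(F)=-\int\sqrt F\,\Omega\sqrt F\,d\nu$. The Cauchy--Schwarz
inequality gives
\begin{equation}\label{eq:swap}
  \abs{\int\bigl(g(\eta^{x,y})-g(\eta)\bigr)F\,d\nu}
  \le2\norm g_\infty\hd(x,y).
\end{equation}
For distinct sites, transpositions satisfy
$(y\,y')=(x\,y')(x\,y)(x\,y')$. Since they preserve $\nu$,
\begin{equation}\label{eq:triangle}
  \hd(y,y')\le\hd(x,y)+2\hd(x,y').
\end{equation}
We use two standard inequalities for finite Markov chains, neither of
which requires reversibility \cite[Appendix 1]{KL}. If $F_t$ is the
density at time $t$ and $V$ is any function, then
\begin{gather}
  2\int_0^\infty\cD(F_t)\,dt\le\int F_0\log F_0\,d\nu\le M^d\log2,
  \label{eq:entropy}\\
  \log\E_\nu\exp\int_0^tV(\eta_s)\,ds
  \le t\sup_F\Bigl\{\int VF\,d\nu-\cD(F)\Bigr\}.\label{eq:FK}
\end{gather}

Fix $e$ with $p(e)>0$, and define the microscopic flux
\[
  q^\eta(x)=\tfrac12\bigl(\eta(x+e)-\eta(x)\bigr)^2 .
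\]
Its mean under $\nu_\rho$ is $f(\rho)$. The first lemma says that after
filtering, any exclusion process nearly solves
$\partial_t\eta+\cA q^\eta=0$.

\begin{lemma}\label{lem:CL}
  Let $\eta_t$ have a translation invariant initial law, and let
  $\kappa$ be $P_\sigma$ or $U_\sigma$. Then, for $0<t\le\sigma$,
  \begin{equation}\label{eq:filteredCL}
    \norm{\kappa\Bigl(\eta_t-\eta_0+\int_0^t\cA q^{\eta_s}\,ds\Bigr)}
    \le C\sqrt{t/\sigma}.
  \end{equation}
\end{lemma}

\begin{proof}
  Put $q_z=\frac12(\nabla_z\eta)^2$, so that $q^\eta=q_e$ and
  $\eta(x)(1-\eta(x+z))=q_z(x)-\frac12\nabla_z\eta(x)$. Then
  \[
    \Omega\eta(x)=\cS\eta(x)+\sum_zp(z)\bigl(q_z(x-z)-q_z(x)\bigr)
    =\cS\eta(x)-\cA q^\eta(x)+Y(x),
  \]
  where
  \begin{align*}
    Y(x)&=\sum_zp(z)\bigl(W_z(x-z)-W_z(x)\bigr),\\
    W_z(x)&=\tfrac12\bigl(q_z(x)-q_e(x)\bigr)
    +\tfrac12\bigl(q_z(x)-q_e(x+z)\bigr).
  \end{align*}
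  The bracket in \eqref{eq:filteredCL} is therefore
  $\int_0^t\cS\eta_s\,ds+\mathcal M_t+\bar Y$, where $\mathcal M_t$ is a
  field of martingales and $\bar Y=\int_0^tY_s\,ds$. By
  \eqref{eq:symbols},
  $\psi\abs{\hat\kappa}^2\le\psi\abs{\hat\kappa}\le1/\sigma$. Thus the
  first term contributes at most $t/\sigma$. The quadratic variation of
  the second gives
  \[
    \norm{\kappa\mathcal M_t}^2
    \le t\sum_{x,z}p(z)\bigl(\nabla_z\kappa(x)\bigr)^2
    =2t\int\psi\abs{\hat\kappa}^2d\theta\le2t/\sigma .
  \]

  We estimate $\bar Y$ on $\mathbb T_M$, with $M$ so large that
  $e\not\equiv0$. Let $z\not\equiv0$. The function $q_z(x)$ is obtained
  from $q_e(x)$ by exchanging $x+e$ and $x+z$. It is also obtained from
  $q_e(x+z)$ by exchanging $x+z+e$ and $x$. Since $0\le q_e\le\frac12$,
  \eqref{eq:swap} and \eqref{eq:triangle} give
  \[
    \abs{\int W_z(x)F\,d\nu}
    \le w_{x,z}:=\hd(x,x+z)+\hd(x,x+e)+\hd(x+z,x+z+e).
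  \]
  Note that $\sum_{x,z}p(z)w_{x,z}^2\le36\,\cD(F)/p(e)$. For a
  deterministic function $G$ on $\mathbb T_M$, let
  \[
    V=\sum_xG(x)Y(x)=\sum_{x,z}p(z)\nabla_zG(x)\,W_z(x),\qquad
    \cE(G)=\frac12\sum_{x,z}p(z)\bigl(\nabla_zG(x)\bigr)^2 .
  \]
  The terms with $z\equiv0$ vanish. With $c=18/p(e)$, the
  Cauchy--Schwarz inequality yields
  $\int VF\,d\nu\le2\sqrt{c\,\cE(G)\cD(F)}\le\cD(F)+c\,\cE(G)$. By
  \eqref{eq:FK},
  \begin{equation}\label{eq:subgauss}
    \E_\nu\exp\sum_xG(x)\bar Y(x)\le\exp\bigl(ct\,\cE(G)\bigr).
  \end{equation}

  Take $G=\lambda\kappa^*g$, where the $g(x)$ are independent standard
  Gaussian variables and $\lambda^2=\sigma/(4ct)$. The symbols on the
  torus are restrictions of those on $\Z^d$, so
  $ct\,\cE(G)\le\frac14\sum_xg(x)^2$. Averaging \eqref{eq:subgauss} over
  $g$, we find
  \[
    \E_\nu\exp\Bigl(\frac{\lambda^2}2\sum_x(\kappa\bar Y(x))^2\Bigr)
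    \le2^{M^d/2}.
  \]
  Every initial density is at most $2^{M^d}$. Jensen's inequality and
  translation invariance therefore give, for our initial law,
  \[
    \E\bigl(\kappa\bar Y(0)\bigr)^2\le3\lambda^{-2}\log2\le Ct/\sigma .
  \]
  As $\kappa Y(0)$ is a continuous function of the configuration, this
  bound persists when $M\to\infty$.
\end{proof}

Part \textbf{c} of the theorem follows at once.

\begin{proof}[Proof of \eqref{eq:lower}]
  By \eqref{eq:symbols}, the operator $\cA U_\alpha$ has norm at most
  $1/\alpha$. Lemma \ref{lem:CL} thus gives
  \begin{equation}\label{eq:slow}
    \norm{U_\alpha(\eta_t-\eta_0)}\le C\sqrt{t/\alpha},
    \qquad t\le\alpha .
  \end{equation}
  Combine this with $\norm{\eta_t-\xi_t}^2=\Delta(t)$ and
  \eqref{eq:bernoulli}.
\end{proof}

For part \textbf{b} we must replace the filtered flux by a function of
the filtered density. The error is controlled by the entropy
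production.

\begin{lemma}\label{lem:production}
  Let $\eta_t$ have a translation invariant initial law. There is a
  function $\cI\ge0$ with $\int_0^\infty\cI\,dt\le2$ such that, for
  $0<s\le\sigma$, local $g$, and $p(z)>0$,
  \begin{gather}
    \abs{\E g(\eta_t^{x,x+z})-\E g(\eta_t)}
    \le2\norm g_\infty\sqrt{\cI(t)/p(z)},\label{eq:exch}\\
    \norm{P_s\eta_t}^2-\norm{P_\sigma\eta_t}^2
    \le2\sigma\cI(t)+2\gamma(s).\label{eq:twoblock}
  \end{gather}
\end{lemma}

\begin{proof}
  On $\mathbb T_M$ the density $F_t$ is translation invariant, so
  $\hd_z=\hd(x,x+z)$ does not depend on $x$. Set
  $\cI_M(t)=\sum_zp(z)\hd_z^2$ and $\cI=\liminf_M\cI_M$. By
  \eqref{eq:entropy} and Fatou's lemma, $\int\cI\le2\log2$. The bound
  \eqref{eq:exch} follows from \eqref{eq:swap}.

  Let $\kappa$ be the periodization of $P_r$, fix $z$, and put
  \[
    X=\sum_x\kappa(x)\nabla_z\eta(x)=\sum_yk(y)\eta(y),\qquad
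    k(y)=\kappa(y-z)-\kappa(y),\qquad N_z=\sum_yk(y)^2 .
  \]
  For each $x$ we have $X=X_x+\frac12\nabla_zk(x)\nabla_z\eta(x)$, where
  $X_x$ is invariant under the exchange of $x$ and $x+z$. In particular,
  $\abs{X-X_x}\le\sqrt{N_z}$. Since $\nabla_z\eta(x)$ changes sign under
  this exchange,
  \begin{align*}
    \E\bigl[\nabla_z\eta(x)X_x\bigr]
    &=\frac12\int\nabla_z\eta(x)X_x
      \bigl(F_t(\eta)-F_t(\eta^{x,x+z})\bigr)\,d\nu\\
    &\le\hd_z\sqrt{\E X_x^2}
      \le\hd_z\bigl(\sqrt{\E X^2}+\sqrt{N_z}\bigr).
  \end{align*}
  Multiply by $\kappa(x)$ and sum over $x$. The number
  $\E(\nabla_z\eta(x))^2\le1$ does not depend on $x$, and
  $\sum_x\kappa(x)\nabla_zk(x)=N_z$. Hence
  \[
    \E X^2\le\hd_z\bigl(\sqrt{\E X^2}+\sqrt{N_z}\bigr)+\tfrac12N_z,
    \qquad\text{so}\qquad \E X^2\le2\hd_z^2+2N_z .
  \]
  Sum against $p(z)$ and let $M\to\infty$. By \eqref{eq:spectral},
  \[
    -\frac{d}{dr}\norm{P_r\eta_t}^2
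    =\sum_zp(z)\norm{\nabla_zP_r\eta_t}^2
    \le2\cI(t)+4\int\psi e^{-2r\psi}d\theta=2\cI(t)-2\gamma'(r).
  \]
  Integration over $s\le r\le\sigma$ gives \eqref{eq:twoblock}.
\end{proof}

In the next lemma and in the proof of \eqref{eq:upper}, $h_n\to\infty$
is a sequence of time scales, $L,\Lambda\ge1$ are fixed, and
$\sigma=\Lambda h_n$. We write $\avg_t$ for the average over
$0\le t\le Lh_n$, and $X\approx Y$ if
$\avg_t\norm{X_t-Y_t}\to0$ as $n\to\infty$. The index $n$ is mostly
suppressed.

\begin{lemma}\label{lem:LE}
  Consider a sequence of exclusion processes with translation invariant
  initial laws, whose functions $\cI_n$ satisfy
  \begin{equation}\label{eq:quiet}
    \int_{\delta h_n}^{h_n/\delta}\cI_n(t)\,dt\to0
    \qquad\text{for every $\delta\in(0,1)$}.
  \end{equation}
  Then
  \begin{equation}\label{eq:LE}
    \lim_{s\to\infty}\limsup_{n\to\infty}\,
    \avg_t\norm{P_s\eta_t-P_\sigma\eta_t}=0
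    \qquad\text{and}\qquad P_\sigma q^\eta\approx f(P_\sigma\eta).
  \end{equation}
\end{lemma}

\begin{proof}
  Fix $s$, and let
  $\Gamma(t)=\norm{P_s\eta_t}^2-\norm{P_\sigma\eta_t}^2$. Use
  $\Gamma\le1$ for $t\le\delta h_n$ and \eqref{eq:twoblock} for larger
  $t$, and then let $\delta\to0$. This gives
  $\limsup_n\avg_t\Gamma\le2\gamma(s)$. Since
  $0\le\hat P_\sigma\le\hat P_s$, we have
  $\norm{P_s\eta_t-P_\sigma\eta_t}^2\le\Gamma(t)$, and the first claim
  follows.

  With $u=P_s\eta$, write
  \[
    P_\sigma q^\eta-f(P_\sigma\eta)
    =P_{\sigma-s}\bigl(P_sq^\eta-f(u)\bigr)
    -\bigl[P_{\sigma-s}(u^2)-(P_{\sigma-s}u)^2\bigr].
  \]
  The square bracket takes values in $[0,1]$ and has mean $\Gamma$, so
  its norm is at most $\sqrt\Gamma$. By \eqref{eq:exch}, every weak
  limit of the time-averaged laws of $\eta_t$ is invariant under the
  exchanges $(x,x+z)$ with $p(z)>0$. By \eqref{eq:irr}, these generate
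  all finite permutations. By de Finetti's theorem, the limit is a
  mixture of Bernoulli measures. Under $\nu_r$, the variables
  $P_sq^\eta(0)$ and $u(0)$ have means $f(r)$ and $r$, and variances at
  most $C\gamma(s)$. They are continuous functions of $\eta$, so
  \[
    \limsup_n\,\avg_t\norm{P_sq^\eta-f(u)}^2\le C\gamma(s).
  \]
  Letting $s\to\infty$ proves the second claim.
\end{proof}

We also need Liggett's ordering lemma \cite{Liggett76}. We include a
proof under the weak irreducibility assumption \eqref{eq:irr}.

\begin{lemma}\label{lem:order}
  Let $m$ be a translation invariant stationary law for the coupled pair
  $(\eta,\xi)$, whose second marginal is $\nu_\rho$ with $0<\rho<1$.
  Then $m$-almost surely there are no two discrepancies of opposite
  signs.
\end{lemma}

\begin{proof}
  If a cylinder event is $m$-null, so is the event that a given ring
  leads into it. This follows by integrating the generator applied to
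  its indicator. Hence a local pattern has positive probability whenever
  finitely many rings produce it from a pattern of positive probability.

  Join $x$ and $x+z$ by an edge if $p(z)+p(-z)>0$. This graph is
  connected. Suppose that opposite discrepancies occur with positive
  probability at $x$ and $y$, and choose such a pair at minimal graph
  distance. By \eqref{eq:contraction} and stationarity, the distance is
  at least two. Let $x+z$ be the next site on a shortest path from $x$
  to $y$.

  Assume that $p(z)>0$. Since $\rho<1$, there is almost surely a least
  $j\ge1$ such that $x+jz$ is not occupied in both copies. We may
  restrict to a fixed $j$ and a fixed state at $x+jz$. Ring the clocks
  $(x+iz,x+(i+1)z)$ in the order $i=j-1,\dots,1$. This carries the state
  at $x+jz$ to $x+z$. If that state is a discrepancy opposite to the one
  at $x$, we have a pair at distance one. Otherwise $y$ is not among
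  $x+z,\dots,x+jz$, so it is unchanged. The site $x+z$ is then either a
  discrepancy of the same sign as the one at $x$, or it is empty in both
  copies and becomes such a discrepancy when $(x,x+z)$ rings. Each case
  contradicts minimality.

  If $p(-z)>0$, interchange particles and holes and use $\rho>0$.
\end{proof}

We can now carry out the argument behind \eqref{eq:intro-riccati}.

\begin{proof}[Proof of \eqref{eq:upper}]
  Suppose the claim fails for some $\eps>0$. Since $\Delta\le1$, there
  are coupled pairs, densities $\rho_n$, and sizes $\alpha_n\to\infty$
  with
  \[
    \norm{U_{\alpha_n}\eta_0-\rho_n}\to0,\qquad
    \Delta_n(\alpha_n)>\eps .
  \]
  In particular, $\E\eta_0-\rho_n\to0$. Along a subsequence,
  $\rho_n\to\rho$. The limit lies in $(0,1)$, because $\Delta_n$ is
  bounded both by $\E\eta_0+\rho_n$ and by $2-\E\eta_0-\rho_n$.

  \smallskip\noindent\emph{Step 1: splitting into two conserved parts.}
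  Along a further subsequence, $\Delta_n(\alpha_n/j)$ converges for
  every integer $j\ge1$. The limits increase with $j$ to some
  $\Delta_*\ge\eps$. Choose $t_n=\alpha_n/j_n$, where $j_n\to\infty$ so
  slowly that
  \begin{equation}\label{eq:tn}
    t_n\to\infty,\qquad\Delta_n(t_n)\to\Delta_*,\qquad
    \norm{U_{t_n}\eta_0-\rho_n}\to0 .
  \end{equation}
  The last requirement can be met by \eqref{eq:sizes}. Since $\Delta_n$
  is non-increasing,
  \begin{equation}\label{eq:plateau}
    \Delta_n(t_n+r_n)\to\Delta_*\qquad
    \text{whenever $0\le r_n=o(\alpha_n)$}.
  \end{equation}

  From now on we measure time from $t_n$, and we denote the original
  initial configuration by $\eta_{\mathrm{in}}$. Let $\zeta_t$ be a third
  coupled copy with $\zeta_0=\eta_0\vee\xi_0$. Then
  $\zeta_t\ge\eta_t\vee\xi_t$. Define
  \[
    Z^+=\zeta-\xi,\qquad Z^-=\zeta-\eta,\qquad
    J^+=q^\zeta-q^\xi,\qquad J^-=q^\zeta-q^\eta .
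  \]
  The fields $Z^\pm$ take values in $\{0,1\}$, and
  $Z^\pm-(\eta-\xi)^\pm=\zeta-\eta\vee\xi\ge0$. The three densities are
  conserved, so
  \begin{equation}\label{eq:parts}
    \E\abs{Z_t^\pm-(\eta_t-\xi_t)^\pm}
    =\tfrac12\bigl(\Delta_n(t_n)-\Delta_n(t_n+t)\bigr),\qquad
    \E Z_0^\pm\to\tfrac12\Delta_* .
  \end{equation}

  \smallskip\noindent\emph{Step 2: choice of the filter size.}
  Let $\cI_n$ be the sum of the functions that Lemma
  \ref{lem:production} provides for $\eta$, $\xi$ and $\zeta$. Its
  integral is at most $6$. Cut $[t_n,\alpha_n]$ into $k_n$ intervals
  with a common ratio of endpoints, where both $k_n$ and this ratio tend
  to infinity. On one of them the integral of $\cI_n$ is at most
  $6/k_n$. Let $h=h_n$ be its geometric midpoint. Then
  \eqref{eq:quiet} holds for all three processes, and
  \[
    t_n/h\to0,\qquad h/\alpha_n\to0 .
  \]
  Write $U=U_h$. By \eqref{eq:slow}, \eqref{eq:sizes},
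  \eqref{eq:bernoulli} and \eqref{eq:tn},
  \begin{equation}\label{eq:balanced}
    \norm{U(Z_0^+-Z_0^-)}\le C\sqrt{t_n/h}
    +\norm{U_{t_n}\eta_{\mathrm{in}}-\rho_n}+\sqrt{\omega(h)}\to0 .
  \end{equation}
  Fix $\Lambda\ge L\ge1$, to be chosen below, and set
  \[
    \sigma=\Lambda h,\qquad a=P_\sigma Z^+,\qquad b=P_\sigma Z^-,\qquad
    \Theta(t)=\ip{b_t}{Ua_t}\in[0,1].
  \]
  By \eqref{eq:balanced}, \eqref{eq:positive} and \eqref{eq:parts},
  \begin{equation}\label{eq:start}
    \Theta(0)=\ip{b_0}{Ub_0}+o(1)\ge\tfrac14\Delta_*^2-o(1).
  \end{equation}

  \smallskip\noindent\emph{Step 3: the fluxes of the two parts.}
  By the Feller property, every weak limit of the laws of
  $(\eta_t,\xi_t)$ averaged over $[0,Lh]$ is stationary. Lemma
  \ref{lem:order} applies to it. Hence, for fixed $s$,
  \[
    \avg_t\ip{P_s(\eta_t-\xi_t)^+}{P_s(\eta_t-\xi_t)^-}\to0 .
  \]
  By \eqref{eq:parts} and \eqref{eq:plateau}, we may replace
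  $(\eta_t-\xi_t)^\pm$ by $Z^\pm_t$. By the first statement in
  \eqref{eq:LE}, we may then replace $P_s$ by $P_\sigma$. Thus
  $\avg_t\ip{a_t}{b_t}\to0$, and so $ab\approx0$.

  Next, $P_\sigma\xi\approx\rho$ by \eqref{eq:bernoulli}. Therefore
  $P_\sigma\zeta\approx\rho+a$ and $P_\sigma\eta\approx\rho+a-b$. With
  $c=1-2\rho$, the second statement in \eqref{eq:LE} gives
  \begin{equation}\label{eq:fluxes}
    \begin{aligned}
      P_\sigma J^+&\approx f(\rho+a)-f(\rho)=ca-a^2,\\
      P_\sigma J^-&\approx f(\rho+a)-f(\rho+a-b)
      =cb+b^2-2ab\approx cb+b^2 .
    \end{aligned}
  \end{equation}

  \smallskip\noindent\emph{Step 4: growth of the interaction.}
  Define
  \[
    \tilde a_t=a_0-\int_0^t\cA P_\sigma J^+_r\,dr,\qquad
    \tilde b_t=b_0-\int_0^t\cA P_\sigma J^-_r\,dr,\qquad
    Q(t)=\bigl\langle\tilde b_t,U\tilde a_t\bigr\rangle,
  \]
  and put $\beta=\sqrt{L/\Lambda}\le1$. We apply Lemma \ref{lem:CL} to
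  $\eta$, $\xi$ and $\zeta$ separately. For $t\le Lh$ this gives
  \begin{equation}\label{eq:close}
    \|\tilde a_t-a_t\|+\|\tilde b_t-b_t\|+\abs{Q(t)-\Theta(t)}
    \le C\beta .
  \end{equation}
  The function $Q$ is Lipschitz continuous. As $\cA$ is skew-adjoint,
  \[
    hQ'=\bigl\langle P_\sigma J^-,h\cA U\tilde a\bigr\rangle
    -\bigl\langle\tilde b,h\cA UP_\sigma J^+\bigr\rangle .
  \]
  By \eqref{eq:symbols}, the operator $h\cA U$ has norm at most one, so
  we may remove the tildes at a cost $C\beta$. Now use
  \eqref{eq:resolvent}. The operator $h\cS UP_\sigma$ has norm at most
  $1/\Lambda\le\beta$. Hence
  \[
    hQ'\ge\ip{P_\sigma J^-}{(U-I)a}-\ip b{(U-I)P_\sigma J^+}-C\beta .
  \]
  Insert \eqref{eq:fluxes}. The terms containing $c$ cancel, and we are
  left with
  \[
    hQ'\ge\ip{b^2}{Ua}+\ip b{U(a^2)}-\ip{b^2}a-\ip b{a^2}-C\beta-R_n,
  \]
  where $\avg_t\abs{R_n}\to0$. The third and fourth terms are each at
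  most $\ip ab$ in absolute value, so their time averages vanish by Step
  3. The second term is non-negative. Since $0\le a\le1$ and $U$ is a
  probability kernel, Jensen's inequality gives
  \[
    \ip{b^2}{Ua}\ge\sum_zU(z)\,\E\bigl[(b(0)a(z))^2\bigr]\ge\Theta^2 .
  \]
  We integrate in time and use \eqref{eq:start} and \eqref{eq:close}.
  Uniformly for $0\le t\le Lh$,
  \begin{equation}\label{eq:riccati}
    \Theta(t)\ge\tfrac14\Delta_*^2+\frac1h\int_0^t\Theta(r)^2\,dr
    -CL\sqrt{L/\Lambda}-o(1).
  \end{equation}

  Let $\vartheta=\Delta_*^2/8$. Choose $L>\vartheta^{-2}$, and then
  $\Lambda$ so large that $CL\sqrt{L/\Lambda}\le\vartheta/2$. For large
  $n$, \eqref{eq:riccati} shows first that $\Theta\ge\vartheta$ on
  $[0,Lh]$, and then that $\Theta(Lh)\ge L\vartheta^2>1$. This
  contradicts $\Theta\le1$.
\end{proof}

It remains to prove part \textbf{a}.

\begin{proof}[Proof of \eqref{eq:conv}]
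  If $\mu$ is ergodic with density $\rho$, then
  $\norm{U_\alpha\eta_0-\rho}\to0$ by Lemma \ref{lem:filter}. Since
  $\eps$ in \eqref{eq:upper} is arbitrary, $\Delta(t)\to0$. If $g$
  depends on $k$ sites, then
  \[
    \abs{\E g(\eta_t)-\int g\,d\nu_\rho}\le2k\norm g_\infty\Delta(t),
  \]
  which gives the weak convergence. The statement for a general
  translation invariant $\mu$ follows from the ergodic decomposition and
  dominated convergence.
\end{proof}

\section{The hydrodynamic limit}\label{sec:hydro}

In this section $p$ has finite range and satisfies \eqref{eq:irr}. Let
$u_0:\R^d\to[0,1]$ be measurable, and let $u_0^N(x)$ be its average over
the cell $(x+[0,1)^d)/N$. Take independent uniform variables $V_x$ on
$[0,1]$, and let $\xi^N$ start from the product configuration
$\xi_0^N(x)=\mathbf 1\{V_x\le u_0^N(x)\}$. For irreducible walks,
Rezakhlanou \cite{Rezakhlanou} proved that for $t>0$ and
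$\varphi\in C_c(\R^d)$,
\begin{equation}\label{eq:hydro}
  N^{-d}\sum_x\varphi(x/N)\,\xi^N_{Nt}(x)\longrightarrow
  \int_{\R^d}\varphi(y)u(y,t)\,dy\quad\text{in probability},
\end{equation}
where $u$ is the entropy solution of \eqref{eq:CL} with initial data
$u_0$. The uniformity in \eqref{eq:upper} lets us replace the product
structure by a condition on the filtered density.

\begin{theorem}\label{thm:hydro}
  Let $\eta_0^N$ be deterministic or random configurations, independent
  of the $V_x$, such that for every $R>0$
  \begin{equation}\label{eq:data}
    \lim_{\tau\to0}\limsup_{N\to\infty}N^{-d}\sum_{\abs x\le RN}
    \E\abs{U_{\tau N}\eta_0^N(x)-u_0^N(x)}=0 .
  \end{equation}
  Then, under the basic coupling, for all $t,R>0$,
  \begin{equation}\label{eq:merge}
    N^{-d}\sum_{\abs x\le RN}
    \Prob\bigl(\eta^N_{Nt}(x)\ne\xi^N_{Nt}(x)\bigr)\to0 .
  \end{equation}
  In particular, if the walk is irreducible, then \eqref{eq:hydro} holds
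  with $\eta^N$ in place of $\xi^N$.
\end{theorem}

\begin{proof}
  Discrepancies are never created, and each one makes jumps of bounded
  size at rate at most two. Hence
  $\sum_xe^{-\abs x/N}\Prob(\eta^N_s(x)\ne\xi^N_s(x))$ grows at most by
  a factor $e^{Ct}$ over a time interval of length $Nt$. It therefore
  suffices to show, for every $R$, that the left side of
  \eqref{eq:merge} with $t=\tau$ tends to zero when $N\to\infty$ and
  then $\tau\to0$.

  Fix $\eps,r>0$, and tile $\Z^d$ by cubes $K$ of side
  $\lfloor rN\rfloor$. Write $\avg_K$ for the average over $x\in K$, and
  let $\rho_K=\avg_Ku_0^N$. Let $\eta^K$ start from the periodic
  extension of the restriction of $\eta_0^N$ to $K$, and let $\xi^K$
  start from $\mathbf 1\{V_x\le\rho_K\}$. All processes use the same
  clocks. The kernel $U_{\tau N}$ has first absolute moment at most
  $C\tau N$, so
  \[
    \avg_K\E\abs{U_{\tau N}\eta_0^K-\rho_K}^2
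    \le\avg_K\E\abs{U_{\tau N}\eta_0^N-\rho_K}+C\tau/r .
  \]
  After a shift by a uniform element of $K$, the pair $(\eta^K,\xi^K)$
  is translation invariant. Thus, for $\tau N\ge\alpha_\eps$,
  \eqref{eq:upper} gives
  \[
    \avg_K\E\abs{\eta^K_{\tau N}-\xi^K_{\tau N}}
    \le\eps+C_\eps\avg_K\E\abs{U_{\tau N}\eta_0^K-\rho_K}^2 .
  \]
  Discrepancies between any two copies enter $K$ at total rate at most
  $C(rN)^{d-1}$. Consequently
  \[
    \avg_K\E\Bigl(\abs{\eta^N_{\tau N}-\eta^K_{\tau N}}
    +\abs{\xi^N_{\tau N}-\xi^K_{\tau N}}\Bigr)
    \le\avg_K\abs{u_0^N-\rho_K}+C\tau/r .
  \]
  Together, these estimates bound
  $\avg_K\E|\eta^N_{\tau N}-\xi^N_{\tau N}|$ by
  \[
    \eps+(1+C_\eps)\Bigl(\avg_K\E\abs{U_{\tau N}\eta_0^N-u_0^N}
    +\avg_K\abs{u_0^N-\rho_K}+C\tau/r\Bigr).
  \]
  Multiply by $\abs K/N^d$ and sum over the cubes that meet
  $\{\abs x\le RN\}$. Then let $N\to\infty$, $\tau\to0$, $r\to0$ and
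  $\eps\to0$, in this order. The first term in the bracket vanishes by
  \eqref{eq:data}, and the second by the continuity of translations in
  $L^1_{\mathrm{loc}}$.
\end{proof}

\begin{remark}
  Condition \eqref{eq:data} holds if the averages of $\eta_0^N$ over
  cubes of side $\ell_N=o(\sqrt N)$ converge to $u_0$ in
  $L^1_{\mathrm{loc}}$, in mean. To see this, let $\kappa_N$ be the
  averaging kernel. Since $\psi(\theta)\ge\abs\theta^2/C$ on
  $[-\pi,\pi]^d$, the symbol of $U_{\tau N}(I-\kappa_N)$ is at most
  $C\ell_N/\sqrt{\tau N}$ in modulus. This bounds the operator on
  $\ell^2(\Z^d)$. The bound can be localized, because the kernel
  $U_{\tau N}$ has mass at most $C\tau/r$ outside the ball of radius
  $rN$. The same tail bound shows that $U_{\tau N}u_0^N$ is close to
  $u_0^N$ for small $\tau$.
\end{remark}

\section{Examples}\label{sec:examples}

For fixed $m\in\Z^d\setminus\{0\}$ and an integer $w\ge1$, call the
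configuration
\[
  \eta(x)=\mathbf 1\{(m\cdot x\bmod 2w)<w\}
\]
\emph{stripes of width $w$}. We assume that the coordinates of $m$ are
coprime, and we shift the stripes uniformly at random. The spectral
measure of $\eta-\frac12$ is carried by the points $\pi jm/w$ with $j$
odd and $\abs j\le w$, and its weights are comparable to $j^{-2}$. The
criterion of Remark \ref{rem:criterion} can therefore be checked from
the behaviour of $\psi$ and $\chi$ near the origin.

\subsection{One space dimension}

For totally asymmetric nearest-neighbour jumps, $p(1)=1$, the filter is
\[
  U_\alpha X(x)=\frac1{1+\alpha}\sum_{j\ge0}
  \Bigl(\frac\alpha{1+\alpha}\Bigr)^jX(x+j).
\]
This is the lattice form of the one-sided exponential filter in
\cite{CKR}. In this case \eqref{eq:conv} is Andjel's theorem, and
stripes of width $w$ relax on the time scale $w$.

Now let $p(z)$ be proportional to $z^{-1-\lambda}$ for $z\ge1$ and zero
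otherwise, with $0<\lambda<1$. The jumps have no mean, and
\eqref{eq:CL} has no meaning, but Theorem \ref{thm:main} applies
unchanged. Here $\abs{\psi(\theta)-i\chi(\theta)}$ is comparable to
$\abs\theta^\lambda$, so stripes of width $w$ relax on the time scale
$w^\lambda$.

\subsection{Several space dimensions}

Let $d=2$ and $p((1,0))=p((0,1))=\frac12$, so that
$v=(\frac12,\frac12)$. For $m=(1,1)$, the symbol $\chi(\pi m/w)$ is of
order $1/w$, and the stripes relax on the time scale $w$. For
$m=(1,-1)$, the stripes are parallel to the drift. Then $\chi$ vanishes
at multiples of $m$ and $\psi(\pi m/w)$ is of order $w^{-2}$, so the
time scale is $w^2$. The same filter thus detects both the hyperbolic
and the diffusive mechanism.

Finally, let $p$ satisfy \eqref{eq:irr} in any dimension, and let
$\eta_0$ be a deterministic configuration that is periodic in every
direction, with density $\rho$. The uniform measure on its finite orbit
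is ergodic. We apply \eqref{eq:conv} with an independent $\xi_0$ and
condition on the shift. This shows that the process started from
$\eta_0$ itself converges to $\nu_\rho$. For instance, the checkerboard
configuration converges to $\nu_{1/2}$ for every such $p$.

\end{document}
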